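\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CH}{\mathcal H}\newcommand{\CO}{\mathcal O}\newcommand{\CU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\KS}{\mathrm{KS}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
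\numberwithin{equation}{section}

\begin{document}

\title{On the cuspidal subgroups of non-arithmetic modular Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a non-arithmetic Fuchsian lattice with cusps which admits a modular embedding, such as a non-arithmetic Hecke triangle group or Veech group. We prove that the modular units of all the congruence subgroups of $\Gamma$, taken together, form a finitely generated group modulo constants. Hence, at every level, the rank of the cuspidal subgroup of the Jacobian differs from the number of cusps by a bounded amount. For the Hecke groups of odd index at least $5$, the cusps satisfy no linear relation at any level prime to a fixed integer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K\subset\BR$ be a totally real number field, $\Lambda$ an $\CO_K$-lattice in $K^2$, and $\Gamma\subset\SL(\Lambda)$ a non-cocompact lattice of $\SL_2(\BR)$. For a non-zero ideal $\fn$, let $\Gamma(\fn)$ be the kernel of the action of $\Gamma$ on $\Lambda/\fn\Lambda$. A subgroup $\Gamma'\subset\Gamma$ containing some $\Gamma(\fn)$ is a \emph{congruence subgroup}. Write $X_{\Gamma'}$ for the compactification of $\Gamma'\backslash\CH$ and $C(\Gamma')$ for the subgroup of its Jacobian generated by differences of cusps. There is an exact sequence
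\begin{equation}\label{exact}
0\rightarrow\CU(\Gamma')\rightarrow\mathrm{Div}^0(\text{cusps of }\Gamma')\rightarrow C(\Gamma')\rightarrow0,
\end{equation}
where $\CU(\Gamma')$ is the group of \emph{modular units} modulo constants, a modular unit being a rational function whose zeros and poles are cusps. For $\Gamma=\SL_2(\BZ)$, Manin and Drinfeld \cite{Ma,Dr} proved that $C(\Gamma')$ is always finite. Equivalently, there are as many modular units as \eqref{exact} allows (see \cite{KL}).

We say that $\Gamma$ \emph{admits a modular embedding} if, for each $\sigma:K\to\BR$, there is a holomorphic map $\varphi_\sigma:\CH\to\BC\setminus\BR$ with
\[\varphi_\sigma(\gamma z)=\gamma^\sigma\varphi_\sigma(z)\qquad(\gamma\in\Gamma).\]
This holds for all triangle groups with a cusp \cite{CW} and for the Veech groups of all Teichm\"uller curves \cite{Mc,Mo}. The curves $X_{\Gamma'}$ then parametrize abelian varieties with real multiplication and level structure. For triangle groups they replace the classical modular curves in Darmon's programme on generalized Fermat equations \cite{Da} (see also \cite{CV}). Since the arithmetic of the classical modular Jacobians begins with their cuspidal subgroups, one would like to answer the following

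\begin{ques}\label{Q}
Suppose that $\Gamma$ is non-arithmetic and admits a modular embedding. Which cuspidal divisors of its congruence subgroups are torsion? In particular, how much of the Manin--Drinfeld theorem survives?
\end{ques}

The closest earlier results that we know are these:

$\bullet$ Kumar and Mukamel \cite{KM} found, from explicit equations, Teichm\"uller curves of genus two surfaces whose cuspidal subgroup is infinite. For examples among non-congruence subgroups of $\SL_2(\BZ)$, see \cite{BM}.

$\bullet$ Burrin \cite{Bu} showed that the cuspidal subgroup is finite if all Rademacher symbols are rational. She asked when this rationality passes to normal subgroups, for instance of triangle groups.

$\bullet$ Tiwari \cite{Ti} studies Question~\ref{Q} for triangle groups. He finds the orders of certain torsion classes coming from functions on the base curve. By reduction and a certified period computation, he also proves that the five cusps of one curve of level dividing $11$, for the group of signature $(2,5,\infty)$, are independent.

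Our first theorem answers the question at all levels at once. Every relation between cusps comes from one fixed level.

\begin{thm}\label{M1}
Suppose that $\Gamma$ is non-arithmetic and admits a modular embedding. Then $\bigcup_\fn\CU(\Gamma(\fn))$ is finitely generated. Thus there is an integer $N$ such that every modular unit of every congruence subgroup of $\Gamma$ is invariant under $\Gamma(N)$.
\end{thm}

Fix a parabolic element of $\Gamma$, and let $\Gamma_0(\fn)$ be the stabilizer of the reduction modulo $\fn$ of its eigenline in $\Lambda$. The second theorem gives the consequences for the Jacobians.

\begin{thm}\label{M2}
Let $\Gamma$ be as in Theorem~\ref{M1}, and let $h(\Gamma')$ be the number of cusps of $\Gamma'$.
\begin{enumerate}
\item The difference $h(\Gamma')-\operatorname{rank}C(\Gamma')$ is bounded over all congruence subgroups $\Gamma'$.
\item $C(\Gamma_0(\fn))$ is infinite for all but finitely many ideals $\fn$.
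\item Let $\Gamma$ be the Hecke group of signature $(2,k,\infty)$ with $k\geq5$ odd. There is an integer $N'$ such that
\[C(\Gamma')\simeq\BZ^{h(\Gamma')-1}\]
whenever $\Gamma'\supset\Gamma(\fn)$ with $\fn$ prime to $N'$.
\end{enumerate}
\end{thm}

The logarithms of the absolute values of modular units form an Eisenstein series at every place, and by the product formula their constant terms add up to zero. We compare these constant terms with those of a period of the degenerating abelian variety. For units of large level we obtain an asymptotic inequality at every place, which the Schwarz lemma makes strict at an infinite place. This is a contradiction. Such a balance between local capacities is in the tradition of \cite{Bo,CDT}, and the relation between heights of cusps and constant terms of Eisenstein series appears in \cite{Ku}.

Section 2 recalls the geometry. Section 3 shows that vectors fixed by different unipotent elements are almost orthogonal. The constant terms are estimated in Section 4, and the theorems are deduced in Section 5. The appendix contains the eigenvalue bound used at the infinite places.

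Notations: $\CH$ is the upper half plane and $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. The lower left entry of a matrix $g$ is $c(g)$. Absolute values on $\overline\BQ$ extend the usual ones on $\BQ$. The places of $\overline\BQ$ above each place of $\BQ$ carry the Galois invariant probability measure, so the product formula reads $\int\log|\alpha|_w\,dw=0$. The letter $C$ in an estimate is a positive constant which may change from line to line.

\section{Background}

In this section we attach to $\Gamma$ a family of abelian varieties and describe its degenerations.

\textbf{2.1. The abelian scheme.} Let $F$ be the field generated by the numbers $\tr(\gamma)^2$. Put $\CO=\CO_F$, $\CO_p=\CO\otimes\BZ_p$ and $r=[F:\BQ]$. As $\Gamma$ is non-arithmetic, $r>1$ by \cite{Tak}.

It suffices to prove Theorem~\ref{M1} for a subgroup of finite index. The squares in $\Gamma$ generate a quaternion algebra over $F$, which is split because $\Gamma$ has cusps. After shrinking and conjugating, we may therefore assume $K=F$ and $\Gamma\subset\SL_2(\CO)$. By the choice of $F$, the group $\Gamma$ is Zariski dense in $\mathbf G=\mathrm{Res}_{F/\BQ}\SL_2$. Its closure $G$ in $\SL_2(\widehat\CO)$ is open by strong approximation \cite{We}. Shrinking once more, we assume that
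\[G=\textstyle\prod_pG_p\]
is the principal congruence subgroup of a level $N_0$ divisible by $12\operatorname{disc}F$. We write $G(N)$ for its subgroup of level $N$.

Put $Y=\Gamma\backslash\CH$ and $X=X_\Gamma$. The complex tori $(F\otimes\BC)/(\CO\varphi(z)+\CO)$, with $\varphi=(\varphi_\sigma)$ and $\varphi_{\mathrm{id}}(z)=z$, form a polarizable abelian scheme $A\to Y$ with an action of $\CO$ and a full level $N_0$ structure. The monodromy at each cusp is unipotent and non-trivial, so $A$ degenerates there to a torus. Each $\sigma$ gives a rank two summand of the de Rham cohomology, a Hodge line bundle $\omega_\sigma$ on $X$, and a Kodaira--Spencer map $\KS_\sigma$, which is the derivative of $\varphi_\sigma$. No $\varphi_\sigma$ is constant, so $\KS_\sigma\neq0$ and $\deg\omega_\sigma>0$.

\textbf{2.2. Periods.} We use Mumford's uniformization (see \cite[Ch.~II--III]{FC} and \cite[\S\S4--5]{Ra}). Suppose that a polarized $r$-dimensional abelian variety with an action of $\CO$ extends to a semi-abelian scheme over a complete normal noetherian local domain $R$, with closed fibre a split torus $T$. It is then the quotient of a split torus by a lattice $M$. Its periods form a homomorphism
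\[\fa=M\otimes_\CO X^*(T)\rightarrow\mathrm{Frac}(R)^\times,\qquad\mu\mapsto q^\mu.\]
They are units where the scheme is abelian, and $q^\mu$ lies in the maximal ideal for $\mu$ in the positive cone of $\fa$. A Galois element fixing the roots of unity acts on the Tate module by the unipotent matrix given by the Kummer cocycle of the periods. The $q^\mu$ are pulled back from the toroidal charts of the Hilbert moduli scheme, so they agree with the periods of the complex and non-archimedean analytic uniformizations.

At a cusp $c$ with local parameter $t$, we identify $\fa=\fa_c$ with a fractional ideal in such a way that $\ord_tq^\mu=\Tr\mu$. The positive cone then consists of the totally positive elements. Put
\[m_c=\min\{\Tr\mu:\ \mu\in\fa_c\text{ totally positive}\}.\]
In suitable M\"obius coordinates, each $\varphi_\sigma$ maps $\CH$ to $\CH$ and commutes with the local monodromy $z\mapsto z+1$, and
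\begin{equation}\label{period}
q^\mu=\exp\Big(2\pi i\sum_\sigma\sigma(\mu)\varphi_\sigma(z)\Big),\qquad\varphi_\sigma(z)=z+\beta_\sigma+o(1)\quad(\im z\to\infty).
\end{equation}
Apply the Schwarz lemma to $e^{2\pi i\varphi_\sigma}$ as a function of $e^{2\pi iz}$. It gives
\begin{equation}\label{schwarz}
\im\beta_\sigma\geq0,\quad\text{with equality if and only if $\varphi_\sigma$ is a M\"obius map.}
\end{equation}

\textbf{2.3. The congruence tower.} The following rigidity statement is known (cf.~\cite{MV}). We recall the argument.

\begin{lem}\label{rigid}
The pair $(Y,A)$ is defined over a number field. For each of its Galois conjugates, exactly one of the period maps $\varphi_\sigma$ is a M\"obius map.
\end{lem}
\begin{proof}
Conjugate $(Y,A)$ by any automorphism of $\BC$. The new family still degenerates to tori, still has Zariski dense monodromy, and one of its maps $\KS_\sigma$ has no zero. The corresponding $\varphi_\sigma$ pulls the Poincar\'e metric back to a hyperbolic metric, which is complete by \eqref{period}. So $\varphi_\sigma$ is M\"obius. If two period maps were M\"obius, two embeddings would agree on all the $\tr(\gamma)^2$, against Zariski density.

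Hence the integral monodromy representation determines the curve. It also determines the period maps, since an irreducible local system underlies at most one polarizable variation of Hodge structure up to shift \cite{De}. So $(Y,A)$ has only countably many conjugates, and it descends to $\overline\BQ$.
\end{proof}

Fix a field of definition $L\subset\BC$ containing the conjugates of $F$, over which the cusps and the level structure are rational and the tori are split. Let $Y(N)$ be the cover of $Y_{\overline\BQ}$ with group $G/G(N)$, and put $\tilde Y=\varprojlim Y(N)$. Let $\Pi$ be the Galois group of $\tilde Y$ over $Y_L$. It acts on the Tate module $\widehat\CO^2$, contains $G$ as a normal subgroup, and normalizes each $G_p$.

\textbf{2.4. Finite places.} Choose a finite set $S$ of finite places of $L$, containing those which divide $N_0\operatorname{disc}L$, with the following property. Outside $S$, the curve $X$ has a smooth model with disjoint cusps, and $A$ extends to a semi-abelian scheme which is abelian away from the cusps. At $v\in S$ we take, after a finite extension of $L_v$, a semistable model with disjoint smooth cusps on which $A$ extends to a semi-abelian scheme. Such a model exists because $X$ maps to a toroidal compactification of a Hilbert moduli scheme of level $3$ or $4$ prime to $v$ \cite{Ra,DP}. Every fibre is an abelian variety or a torus.

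For a place $w$ of $\overline\BQ$, let $Y_w$ and $\tilde Y_w$ be the complex or Berkovich analytic spaces over the completion of $\overline\BQ$ at $w$. For finite $w$, we use the metric in which a coordinate has logarithm of slope one, and the potential theory of \cite{Th}. Let $\Omega_w\subset Y_w$ be the open set where $A$ has toric reduction. The periods are locally invertible analytic functions on $\Omega_w$, so
\[\eta_w=\min_{\mu\text{ positive}}\big(-\log|q^\mu|_w\big)\]
is positive and superharmonic on $\Omega_w$. Near a cusp $c$ it equals $m_c\log|1/t|_w+O(1)$.

The boundary $\partial\Omega_w$ in $Y_w$ is finite. Its points $\xi$ correspond to the components $Z_\xi$ of the special fibre over which the reduction of $A$ is generically abelian and somewhere toric. If $w$ is not above $S$, there is one such point.

\begin{lem}\label{unip}
Let $\tilde\xi\in\tilde Y_w$ lie above $\xi\in\partial\Omega_w$.
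\begin{enumerate}
\item In some basis of $\widehat\CO^2$, the point $\tilde\xi$ is fixed by an element $u(x)\in G$ with $x\widehat\CO$ open. It is then fixed by each $p$-component of $u(x)$.
\item If $w\mid p$ and $p$ is large enough, then $\tilde\xi$ is fixed by all of $u(\CO_p)$.
\end{enumerate}
\end{lem}
\begin{proof}
It suffices to treat one $\tilde\xi$ above $\xi$. Take the completed local ring of the model at a toric point of $Z_\xi$. Complete its fraction field along a branch of $Z_\xi$ and adjoin all algebraic constants. The absolute Galois group of the resulting field $\mathcal K$ maps to the stabilizer in $G$ of some $\tilde\xi$, and it acts through the Kummer cocycle of the periods.

Scale an element of $\mathcal K^\times$ by a constant to absolute value one, reduce it, and take its order at the toric point. This defines a homomorphism $\mathcal K^\times\to\BZ$. By Kummer duality it is the cocycle of a Galois element. It is non-zero on the periods, which proves (1).

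For (2), the toric point is a cusp. The forms $d\log q^\mu$, for $\mu$ in a basis of $\fa_c$, are linearly independent over $\BC$. Indeed, otherwise the Zariski closure of $\varphi(\CH)$ would be a proper $\Gamma$-stable subvariety of $(\BP^1)^r$. These forms remain independent modulo almost all primes. For large $p$, therefore, $q^\mu$ is a $p$-th power in $\mathcal K$ only if $\mu\in p\fa_c$. Kummer theory now gives (2).
\end{proof}

\section{Vectors fixed by unipotent elements}

In this section we prove the orthogonality statements on which the local estimates rest.

\textbf{3.1. Representations of $G$.} An irreducible complex representation of $G$ is a tensor product of representations of the $G_p$. We denote their dimensions by $d_p$ and put $d=\prod d_p$.

\begin{lem}\label{level}
If $p\nmid N_0$ and the factor at $p$ is non-trivial, then $d_p\geq(p-1)/2$. The representation is trivial on $G(N)$ for some $N\leq Cd^C$.
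\end{lem}
\begin{proof}
The characters of the upper unipotent subgroup of $G_p$ which occur are permuted by the diagonal matrices of $G_p\cap\SL_2(\BZ_p)$. A character of order $p^j>1$ has an orbit of size $(p-1)p^{j-1}/2$ if $p\nmid N_0$, and of size $\gg p^j$ in any case. The same holds for the lower unipotent subgroup. Finally, $u(p^j\CO_p)$ and its transpose generate a group containing the principal congruence subgroup of level $p^{2j}$.
\end{proof}

Let $P_n$ be the orthogonal projection on the vectors fixed by $n$. For unipotent matrices $n=1+\nu$ and $n'=1+\nu'$ over $\CO$ or $\CO_p$, put
\[\theta(n,n')=\tr(\nu\nu'),\qquad\delta(n,n')=\prod_\sigma\sigma(\theta)\prod_{\sigma\neq\sigma'}\big(\sigma(\theta)-\sigma'(\theta)\big).\]
We note that
\begin{equation}\label{theta}
\theta\big(u(x),gu(x)g^{-1}\big)=-x^2c(g)^2/\det g.
\end{equation}

\begin{lem}\label{mix}
There are $C,\epsilon_0>0$ such that, for all primes $p$, all unipotent $n,n'\in G_p$ with $\delta=\delta(n,n')\neq0$, and all irreducible representations of $G_p$,
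\[\|P_nP_{n'}\|\leq C\big(|\delta|_p^{C}\,d_p\big)^{-\epsilon_0}.\]
\end{lem}
\begin{proof}
Put $k=3r$ and consider
\[\Phi:\mathbb A^{2k}\rightarrow\mathbf G,\qquad(s_i,s_i')\mapsto\prod_{i=1}^k(1+s_i\nu)(1+s_i'\nu').\]
First let $(\nu,\nu')$ be any nilpotent pair with $\delta\neq0$ over an algebraically closed field of characteristic zero. The operator $\mathrm{ad}[\nu,\nu']$ multiplies $\nu$ by $2\theta$ and $\nu'$ by $-2\theta$. The components of $\theta$ are distinct and non-zero, so $\nu$ and $\nu'$ generate $\mathfrak{sl}_2^r$. The closures of the images of the partial products grow in dimension until they fill $\mathbf G$. Hence $\Phi$ is dominant, and some maximal minor of its Jacobian matrix is a non-zero polynomial.

By the Nullstellensatz on the scheme of nilpotent pairs, a fixed non-zero integer times a fixed power of $\delta$ lies in the ideal generated by the coefficients of these minors. So for our $p$-adic pair, some minor $J$ has Gauss norm $\|J\|\gg|\delta|_p^C$.

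For $0<\lambda<1$, the subset of $\BZ_p^{2k}$ where $|J|_p<\lambda\|J\|$ has measure at most $C\lambda^{1/C}$, uniformly in $p$. On its complement, fix the variables not involved in the minor, and apply the change of variables formula and B\'ezout's theorem. This shows that the image measure on $G_p$ has density $f\ll(\lambda\|J\|)^{-1}$. By Plancherel's formula, $f$ acts with norm at most $\|f\|_2/\sqrt{d_p}$; this is the multiplicity argument of \cite{SX}. Therefore
\[\|P_nP_{n'}\|^{2k-1}=\|(P_nP_{n'})^k\|\ll\lambda^{1/C}+(\lambda\|J\|d_p)^{-1/2}.\]
We may assume $\|J\|d_p>1$, and we take $\lambda=(\|J\|d_p)^{-1/2}$.
\end{proof}

\textbf{3.2. The residues of a space of units.} Let $\CU=\bigcup_\fn\CU(\Gamma(\fn))$. Modular units are defined over $\overline\BQ$ up to constants, so $\Pi$ acts on $\CU$. \emph{Until the end of Section 4, we suppose that $\CU\otimes\BR$ has infinite dimension.}

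Each space $(\CU\otimes\BR)^{G(N)}$ has finite dimension, and $\Pi$ acts on it through a finite quotient. For an irreducible $\Pi$-submodule of $\CU\otimes\BR$, all complex irreducible $G$-constituents have the same numbers $d_p$. By Lemma~\ref{level}, we can choose a sequence of such submodules $V^*$, and a sequence of primes $p$, with
\[d_p\rightarrow\infty.\]
We may assume that $V^*$ has no $G$-invariants, and that $p$ is either constant or tends to infinity. We omit the index of the sequence and pass to subsequences freely. All limits and implied constants refer to this sequence.

Let $V$ be the dual of $V^*$, with a $\Pi$-invariant Euclidean norm. For a cusp $x$ of $\tilde Y$ above $c$, define $D_x\in V$ by
\[D_x(f)=-\ord_xf,\qquad\text{where }\ord_xt=1.\]
This vector is fixed by the decomposition group $\Pi_x$, and its norm depends only on $c$. The $D_x$ are not all zero. So we can scale the norm in such a way that
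\begin{equation}\label{norm}
\|D_x\|\leq m_c\text{ for all }x,\quad\text{with equality at a fixed cusp $x_0$ above $c_0$.}
\end{equation}
Write $D=D_{x_0}$ and $m=m_{c_0}$. Let $n_0=1+\nu_0\in G_p$ be the $p$-component of the generator of the geometric inertia group at $x_0$.

\begin{defn}
Two sequences $n,n'$ of unipotent elements of $G_p$ are \emph{transverse at $\fp\mid p$} if $|\theta(n,n')|_\fp\gg1$. They are \emph{transverse} if this holds for all $\fp\mid p$, and \emph{generic} if $|\delta(n,n')|_p\gg1$.
\end{defn}

By Lemma~\ref{mix}, we have $\|P_nP_{n'}\|\to0$ on $V$ for generic pairs. A transverse pair need not be generic, since it may generate a form of $\SL_2$ over a smaller field. The Galois action at the cusp compensates for this.

\begin{lem}\label{cusp}
If $n$ is transverse to $n_0$, then $\|P_nD\|\to0$.
\end{lem}
\begin{proof}
Let $b_\mu\in L^\times$ be the leading coefficient of $q^\mu$ at $c_0$. Let $\fa^0$ be the group of $\mu\in\fa_{c_0}$ such that $\Tr\mu=0$ and $b_\mu$ is a root of unity. Its orthogonal complement $W\subset F$ for the trace form contains $1$.

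We claim that $W$ generates the field $F$. By \eqref{period}, we have $\sum\sigma(\mu)\im\beta_\sigma=0$ for $\mu\in\fa^0$, so $(\im\beta_\sigma)_\sigma\in W\otimes\BR$. If $W$ lay in a proper subfield, some $\sigma\neq\mathrm{id}$ would satisfy $\im\beta_\sigma=\im\beta_{\mathrm{id}}=0$. This contradicts \eqref{schwarz} and Lemma~\ref{rigid}. It follows that any two embeddings of $F$ are linearly independent on $W$.

By Kummer theory over the cyclotomic extension of $L$ \cite{Ri}, there is a fixed lattice $W_0\subset W$ such that each $1+x\nu_0$ with $x\in W_0$ is the action on $\CO_p^2$ of an element of $\Pi_{x_0}$. Let $n_x$ be the conjugate of $n$ by such an element, and put $\theta=\theta(n,n_0)$. Then
\[\|P_{n_x}D\|=\|P_nD\|,\qquad\theta(n_x,n_{x'})=-(x-x')^2\theta^2.\]
As a polynomial in $x\in W_0$, the quantity $\delta(n,n_x)$ is, up to sign, a product of linear forms $\sigma(x\theta)$ and $\sigma(x\theta)\pm\sigma'(x\theta)$. By the claim and by transversality, each has $p$-adic Gauss norm $\gg1$. So we can choose $x$ with $n,n_x$ generic.

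For fixed $j$, the elements $n_x,n_{2x},\dots,n_{jx}$ are then pairwise generic. Their fixed spaces are asymptotically orthogonal, whence $j\|P_nD\|^2\leq m^2+o(1)$. As $j$ is arbitrary, the lemma follows.
\end{proof}

\textbf{3.3. Almost invariant vectors.} Let $a\in V$ be a sequence of vectors fixed by unipotent elements $n\in G_p$. We consider two conditions.

(A) There is $g\in\Pi$ such that $n,gng^{-1}$ are generic and $\|ga-a\|^2\ll1+\|a\|$.

(B) For every $\epsilon>0$ and every choice of $\fp\mid p$, there is $g\in\Pi$ such that $n,gng^{-1}$ are transverse at $\fp$ and eventually $\|ga-a\|^2\leq\epsilon(1+\|a\|)$.

Both are preserved when $(a,n)$ is moved by an element of $\Pi$.

\begin{prop}\label{crit}
If (B) holds, it holds with one $g$ for all $\fp\mid p$. If (A) and (B) hold, then $\langle a,D\rangle\to0$.
\end{prop}
\begin{proof}
Choose a basis with $n=u(x)$. By (B) and \eqref{theta}, we have $|x|_\fp\gg1$ for all $\fp$, and transversality at $\fp$ means $|c(g)|_\fp\gg1$. Now
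\[c(g_1n^jg_2)=c(g_1g_2)+jx\,c(g_1)c(g_2).\]
We may assume that each $|c(g_i)|_\fp$ is bounded below or tends to zero. If exactly one is bounded below, then $|c(g_1n^jg_2)|_\fp\gg1$ for all $j$. If both are, this fails for at most one $j\in\{0,\dots,r\}$. So some $j$ works at every $\fp$ at which $g_1$ or $g_2$ works. Repeating this at most $r$ times proves the first assertion.

With $g$ as in (A), the vector $ga$ is fixed by $gng^{-1}$. Hence
\[\|a\|\leq\|P_nga\|+\|a-ga\|\leq o(1)\|a\|+C(1+\|a\|)^{1/2},\]
and $a$ is bounded.

Now take $g$ as in the first assertion. The conjugates of $n$ by $g,ng,\dots,n^rg$ are pairwise transverse. At each $\fp$, the fixed line of $n_0$ can approach the fixed line of at most one of them. So for some $g'=n^jg$, the element $g'ng'^{-1}$ is transverse to $n_0$. It fixes $g'a$, so $\langle g'a,D\rangle\to0$ by Lemma~\ref{cusp}. Finally, $\|g'a-a\|=\|ga-a\|\leq C\sqrt\epsilon$ with $C$ independent of $\epsilon$.
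\end{proof}

\section{The constant terms of the Eisenstein series}

\textbf{4.1.} As $V^*$ has no $G$-invariants, it lifts uniquely, and $\Pi$-equivariantly, to $\CO(\tilde Y)^\times\otimes\BR$. For each place $w$ we define the \emph{Eisenstein series}
\[E:\tilde Y_w\rightarrow V,\qquad E(z)(f)=\log|f(z)|_w.\]
These maps are harmonic, factor through some $Y(N)_w$, and satisfy $E(gz)=gE(z)$ for $g\in\Pi$. Near a cusp $x$ we have $E=D_x\log|1/t|_w+O(1)$.

Fix a totally positive $\mu_0\in\fa_{c_0}$ of trace $m$, and put
\[\kappa_w=\lim_{z\to x_0}\Big(\frac{\langle E(z),D\rangle}{m}+\log|q^{\mu_0}(z)|_w\Big).\]
The singular terms cancel by \eqref{norm}. What is left is a real linear combination, with coefficients independent of $w$, of the numbers $\log|\alpha|_w$ for finitely many leading coefficients $\alpha\in\overline\BQ^\times$. Thus
\begin{equation}\label{product}
\int\kappa_w\,dw=0.
\end{equation}

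\textbf{4.2. The infinite places.}

\begin{prop}\label{arch}
We have $\kappa_w\leq o(1)$ uniformly over the infinite places. There is $\kappa>0$ such that $\kappa_w\leq-\kappa+o(1)$ uniformly over those above the given embedding of $L$.
\end{prop}
\begin{proof}
Write $Y_w=\Gamma_w\backslash\CH$. Only finitely many Fuchsian groups $\Gamma_w$ occur. Map $\CH$ to $\tilde Y_w$ so that $\infty$ goes to $x_0$. Then $\Gamma_w$ is a dense subgroup of $G$. Each parabolic point $x$ gives a cusp of $\tilde Y$, a generator $\gamma_x$ of its stabilizer, and a height function $y_x$, the imaginary part of a coordinate in which $\gamma_x$ is translation by $1$. Let $\sigma_0$ be the embedding whose period map is M\"obius, and let $0<\tau<1/2$.

Suppose that $x\neq x'$ and that the horoballs $y_x\geq\tau$ and $y_{x'}\geq\tau$ meet. Then $\theta=\theta(\gamma_x,\gamma_{x'})\in\CO$ satisfies $0<|\sigma_0\theta|\leq\tau^{-2}$. For large $j$, the element $\gamma_x^j\gamma_{x'}$ is hyperbolic of trace $2+j\theta$. For $\sigma\neq\sigma_0$, the map $\varphi_\sigma$ strictly shortens hyperbolic lengths. As in \cite{SW}, it follows that $|2+j\sigma\theta|<|2+j\sigma_0\theta|$. So $\theta$ generates $F$ and $|\sigma\theta|\leq|\sigma_0\theta|$. Hence $\delta(\gamma_x,\gamma_{x'})$ is a non-zero integer of size at most $\tau^{-C}$.

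We multiply the bounds of Lemma~\ref{mix} over the primes $\ell$ for which $d_\ell$ exceeds a large constant. By Lemma~\ref{level}, the other $d_\ell$ have bounded product. This gives
\begin{equation}\label{orth}
|\langle D_x,D_{x'}\rangle|\ll\tau^{-C}d^{-\epsilon_0/2}\leq\tau^2,
\end{equation}
on choosing $\tau=d^{-\epsilon_1}$ with a small fixed $\epsilon_1>0$.

Fix a smooth function $\chi$ which is $0$ on $(0,1]$ and $1$ on $[2,\infty)$. Consider the $\Gamma_w$-equivariant function
\[E_\tau=\sum_x2\pi y_x\,\chi(y_x/\tau)\,D_x.\]
At any point, $O(1/\tau)$ terms are non-zero. The Laplacian of each term is $O(\tau)$ and is supported in $\tau\leq y_x\leq2\tau$. Unfolding the diagonal terms and applying \eqref{orth} to the others, we get
\[\int_{Y_w}\|\Delta E_\tau\|^2\ll\tau.\]
The function $E-E_\tau$ is bounded, and it is harmonic near the cusps. It has mean zero on $Y(N)_w$ because $V^G=0$. Here we may take $N\leq Cd^C$, by Lemma~\ref{level}. Proposition~\ref{gap} therefore gives
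\[\Big(\int_{Y_w}\|E-E_\tau\|^2\Big)^{1/2}\ll(\log d)^C\tau^{1/2}\rightarrow0.\]

On the strip $1\leq\im z\leq2$, we have $\langle E_\tau,D\rangle=2\pi m^2\im z+O(\tau)$ by \eqref{orth}. The periodic harmonic function $\langle E,D\rangle-2\pi m^2\im z$ is bounded near $\infty$, so its limit there equals its mean over one period of this strip. This limit is thus $o(1)$. By \eqref{period},
\[\kappa_w=-2\pi\sum_\sigma\sigma(\mu_0)\im\beta_\sigma+o(1),\]
where the $\beta_\sigma$ belong to the conjugate family defined by $w$. We conclude by \eqref{schwarz}, Lemma~\ref{rigid} and $r>1$.
\end{proof}

\textbf{4.3. Potential theory at the finite places.} Let $w$ be finite.

\begin{lem}\label{max}
Let $B\geq0$. If $\langle E(\tilde\xi),D\rangle\leq mB$ for every $\tilde\xi$ above $\partial\Omega_w$, then $\kappa_w\leq B$.
\end{lem}
\begin{proof}
For $\epsilon>0$, the function $\langle E,D\rangle/m-(1+\epsilon)\eta_w$ is subharmonic on the inverse image of $\Omega_w$ in $Y(N)_w$. It tends to $-\infty$ at the cusps by \eqref{norm}, and its upper limit at the boundary is at most $B$. The maximum principle gives $\langle E,D\rangle/m\leq\eta_w+B$ as $\epsilon\to0$. Near $x_0$ we have $\eta_w\leq-\log|q^{\mu_0}|_w$.
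\end{proof}

The map $E$ is piecewise affine. Let $E'$ be its derivative along a lifted edge, with respect to length in $Y_w$. Both $\|E\|$ and $\|E'\|$ are defined on $Y_w$.

\begin{lem}\label{energy}
Let $\tilde\xi$ lie above $\xi\in\partial\Omega_w$, and put $a=E(\tilde\xi)$. For fixed $w$ and a fixed finite graph $\Sigma\subset Y_w$ of finite length,
\[\int_\Sigma\|E'\|^2\ll1+\|a\|.\]
If $w$ is not above $S$, the same bound holds, uniformly in $w$, for the integral over the complement of the residue discs of the cusps.
\end{lem}
\begin{proof}
The function $\|E\|$ is subharmonic. By \eqref{norm}, its Laplacian has total mass at most $\sum m_c$, so all its slopes are bounded by $\sum m_c$. Remove fixed open discs around the cusps which do not meet $\Sigma$. At their boundary points, $\|E\|\leq\|a\|+C$. Since $E$ is harmonic, the Laplacian of $\frac12\|E\|^2$ is $\|E'\|^2$ times the length measure. By Green's formula, its mass outside the discs is a sum of boundary values of $\|E\|$ multiplied by slopes of $\|E\|$. This proves the first bound. For the second, remove the residue discs, whose only boundary point is $\xi$.
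\end{proof}

If an arc $I\subset Y_w$ is lifted to a path from $\tilde\xi$ to $\tilde z$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{path}
\|E(\tilde z)-a\|^2\leq\operatorname{length}(I)\int_I\|E'\|^2.
\end{equation}
If moreover $g\in\Pi$ fixes $\tilde z$, then $\|ga-a\|\leq2\|E(\tilde z)-a\|$.

We also need one fact in the residue characteristic. In its proof and in \S4.4 we use the theorems of Zarhin and Mori (see \cite{Za}). For an abelian variety over a global function field, the rational $\ell$-adic Tate module is semisimple for every $\ell$ different from the characteristic, and the $\ell$-torsion is semisimple for almost all $\ell$.

\begin{lem}\label{irred}
Let $w\mid p$, $\fp\mid p$ and $\xi\in\partial\Omega_w$. There is an arc starting at $\xi$ such that, for every type $2$ point $z\neq\xi$ on it and every $\tilde z$ above $z$, the stabilizer of $\tilde z$ in $\Pi$ preserves no line in $F_\fp^2$.
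\end{lem}
\begin{proof}
We first show that some abelian fibre over $Z_\xi$ is not ordinary at $\fp$. Otherwise the $\fp$-part of the formal group is multiplicative over the whole projective curve $Z_\xi$, and it defines an everywhere unramified $\CO_\fp^\times$-valued character. By class field theory, this character is geometrically trivial on a finite cover, defined over some $\BF_Q$. The Frobenius traces on that cover lie in $F$ and have the form $\alpha^e+(Q/\alpha)^e$ at the points of degree $e$. By Chebotarev's theorem and semisimplicity, the $\ell$-adic geometric monodromy is then finite. This is impossible, since there is a toric fibre.

Take an arc from $\xi$ into the residue class of such a non-ordinary point. Over a finite extension of $L_v$, the point $z$ defines a complete discrete valuation ring over which $A$ has good reduction. Suppose that its Galois group preserves a line in $F_\fp^2$. By \cite[Prop.~12]{Tat}, whose proof does not need a perfect residue field, this line comes from a homomorphism $H\to A[\fp^\infty]$ of $p$-divisible $\CO_\fp$-modules.

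The rational covariant de Rham module of $H$ \cite{MM} gives a horizontal line in each $\sigma$-summand belonging to $\fp$. If $\omega_{H^\vee}\neq0$, one of these lines is the Hodge line, contradicting $\KS_\sigma\neq0$. So $H$ is multiplicative. The reduction is then ordinary at $\fp$, a contradiction.
\end{proof}

\textbf{4.4. The boundary values of $E$.}

\begin{prop}\label{fin}
Far enough along the sequence, $\kappa_w\leq0$ for every finite $w$ which is above neither $S$ nor $p$. Over the remaining finite places, $\kappa_w\leq o(1)$ uniformly.
\end{prop}
\begin{proof}
By Lemma~\ref{max}, we have to estimate $\langle a,D\rangle$ for $a=E(\tilde\xi)$, with $\tilde\xi$ above $\xi\in\partial\Omega_w$.

Suppose that $w$ is not above $S$ and has residue characteristic $\ell\neq p$. The covers of level prime to $\ell$ are tame and stay connected in the special fibre. So the stabilizer of $\tilde\xi$ in $G$ surjects onto $\prod_{\ell'\neq\ell}G_{\ell'}$. The reduction at $\xi$ degenerates to a torus and is therefore ordinary, so the image of this stabilizer in $G_\ell$ is triangular. Hence the stabilizer contains the second derived group of $G_p$. That group is open in $G_p$, and equals $G_p$ if $p\nmid N_0$. Once $d_p$ is large it fixes no non-zero vector, so $a=0$.

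For the other places, take any sequence of points $\tilde\xi$. It is enough to verify (A) and (B), by Proposition~\ref{crit}. If $p$ is constant, we add the places above $p$ to $S$. There are two cases.

(I) \emph{The place $w$ lies above a fixed $v\in S$.} The points $\tilde\xi$ form finitely many $\Pi$-orbits, so in checking (A) and (B) we may take $w$ and $\tilde\xi$ fixed. Let $n$ be the $p$-component of the element in Lemma~\ref{unip}(1).

(I.1) \emph{Condition (A) for constant $p$.} By \eqref{theta}, the pair $n,gng^{-1}$ is generic for all $g$ in some coset $g_0G(N_1)$. The curve $Y(N_1)_w$ is connected. Join the images of $\tilde\xi$ and $g_0\tilde\xi$ by a path of finite length, and lift it starting from $\tilde\xi$. The lift ends at $g\tilde\xi$ with $g\in g_0G(N_1)$. Apply \eqref{path} and Lemma~\ref{energy} along this fixed path.

(I.2) \emph{Condition (A) for $p\to\infty$.} Let $\Sigma$ be the skeleton of the semistable model. Its complement is a union of open discs, each lying in one residue class and containing at most one cusp. Over such a disc, $A[p]$ is constant or is given by $p$-th roots of the periods. As $w\nmid p$, the inverse image of the disc in the compactification of $Y(p)_w$ is a union of discs. So the inverse image of $\Sigma$ is connected.

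Let $\mathcal A$ be the set of $g\in G$ such that $\tilde\xi$ and $g\tilde\xi$ are joined by the lift of a path in $\Sigma$ with at most $2e+1$ edges, where $e$ is the number of edges of $\Sigma$. It is symmetric and contains $1$. Any lifted path can be cut into such pieces by inserting round trips to the fibre above $\xi$. So $\mathcal A$ generates $G/G(p)=\SL_2(\CO/p)$. For $g\in\mathcal A$ we have $\|ga-a\|^2\ll1+\|a\|$.

The function $g\mapsto\delta(n,gng^{-1})\bmod p$ is a polynomial of bounded degree, and by \eqref{theta} it is non-zero on $\SL_2(\CO/p)$ for large $p$. We use the usual argument of escape from subvarieties. The functions of at most this degree form a translation invariant space of bounded dimension. Its subspaces vanishing on $\mathcal A^j$ decrease strictly with $j$ until they are zero. So a product of boundedly many elements of $\mathcal A$ satisfies (A).

(I.3) \emph{Condition (B) for $w\nmid p$.} The stabilizer of $\tilde\xi$ in $\Pi$ contains the Galois action on the $p$-power torsion of the reduction of $A$ over the function field of $Z_\xi$. The element $n$ is a non-trivial unipotent on $F_\fp^2$, and also on $(\CO/\fp)^2$ if $p$ is large. By semisimplicity its fixed line is not stable. So (B) holds with $ga=a$.

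(I.4) \emph{Condition (B) for $w\mid p$.} Here $p$ is constant. Lift the arc of Lemma~\ref{irred} starting from $\tilde\xi$, and take a type $2$ point $\tilde z$ on the lift close to $\tilde\xi$. Some $g$ fixing $\tilde z$ moves the line of $n$ in $F_\fp^2$. Now (B) follows from \eqref{path} and Lemma~\ref{energy}.

(II) \emph{We have $w\mid p$ and $p\to\infty$.} By Lemma~\ref{unip}(2), the vector $a$ is fixed by $u(\CO_p)$. For $\fp\mid p$, the line which this group fixes in $A[\fp]$ is the multiplicative subgroup $H$ at the ordinary point $\xi$.

Let $h_0,\dots,h_{f-1}$ be the partial Hasse invariants at $\fp$ on the special fibre, where $N\fp=p^f$. They do not vanish at the cusps. As $\deg\omega_\sigma>0$, they have at least $p-1$ zeros in all, counted with multiplicity. The order of a zero is the order of contact between a Hodge line and the kernel of Verschiebung. That kernel is horizontal, so this order is at most $1+\ord\KS_\sigma$. For large $p$ the reduction of $\KS_\sigma$ is non-zero, and the orders are therefore bounded. So there are $\gg p$ distinct zeros. By Lemma~\ref{energy}, the residue disc $B$ of one of them satisfies
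\begin{equation}\label{small}
\int_B\|E'\|^2\ll(1+\|a\|)/p.
\end{equation}

We claim that some arc from $\xi$ into $B$, of length at most $4\log p$, has a lift from $\tilde\xi$ to a point $\tilde z$ whose stabilizer in $G$ moves $H$.

Observe first that $A[p]$ is constant over any closed disc of radius $p^{-3}$ in $B$. Indeed, a $p$-torsion point of the central fibre extends by smoothness to a section $P$ with $pP\equiv0\pmod{p^3}$. The formal logarithm then corrects $P$ to a $p$-torsion section.

Suppose the claim false, and consider the cover which classifies lines in $A[\fp]$. Its branch through $H$ has local degree one above all points of $B$ within distance $4\log p$ of $\xi$. The rest of $B$ lies in discs of radius $p^{-3}$, where the cover splits. So $H$ extends to a subgroup over all of $B$. Its non-zero points form a torsor under $(\CO/\fp)^\times$, and this torsor is trivial on $B$ because the group has order prime to $p$. On the other hand, by \cite{Ray} its reduction at $\xi$ is the Igusa cover
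\[T^{p^f-1}=\prod_ih_i^{p^i},\]
for a suitable numbering of the $h_i$. The orders $\ord h_i$ are bounded and not all zero, so $0<\sum p^i\ord h_i<p^f-1$ for large $p$. The Igusa cover is thus ramified in the direction of $B$. This contradiction proves the claim.

By \eqref{path} and \eqref{small}, we obtain $g$ with $c(g)$ a unit at $\fp$ and
\[\|ga-a\|^2\ll\frac{\log p}{p}(1+\|a\|).\]
This is (B) for every $n=u(x)$ with $x\in\CO_p^\times$. By the first part of Proposition~\ref{crit}, we may take $c(g)\in\CO_p^\times$. By \eqref{theta}, for large $p$ we can then choose $x$ with $n,gng^{-1}$ generic. This is (A).
\end{proof}

\section{Proof of Theorems~\ref{M1} and \ref{M2}}

\textbf{5.1. Proof of Theorem~\ref{M1}.} Suppose that $\CU\otimes\BR$ has infinite dimension, and take the sequence of \S3.2. The places above $S$, $p$ and $\infty$ have bounded total measure. Those above the given embedding of $L$ have measure at least $1/[L:\BQ]$. By \eqref{product} and Propositions~\ref{arch} and \ref{fin},
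\[0=\int\kappa_w\,dw\leq-\frac{\kappa}{[L:\BQ]}+o(1),\]
which is absurd.

So $\CU$ has finite rank. It is torsion-free, so some $G(N)$ acts trivially on it. Then $G(N)$ acts on each modular unit through a character, and every modular unit is fixed by the closed commutator subgroup of $G(N)$. This subgroup is open. Hence all modular units have a common level, and $\CU$ is finitely generated by \eqref{exact}. \qed

\textbf{5.2. Proof of Theorem~\ref{M2}.} We return to the original group $\Gamma$ and take $N$ as in Theorem~\ref{M1}. For every congruence subgroup $\Gamma'$,
\begin{equation}\label{descent}
\CU(\Gamma')=\CU(\Gamma'\cdot\Gamma(N))\subset\CU(\Gamma(N)).
\end{equation}
Together with \eqref{exact}, this proves (1).

For (2), let $c$ be the cusp of $\Gamma_0(\fn)$ given by the chosen parabolic element. It is unramified over $X_\Gamma$. If it is the only cusp, then $\Gamma_0(\fn)=\Gamma$. Otherwise, if $C(\Gamma_0(\fn))$ is finite, some modular unit has $c$ as its only pole. By \eqref{descent}, $c$ is then a whole fibre of the map to the curve of $\Gamma_0(\fn)\Gamma(N)$, so this map has degree one. In both cases $\Gamma(N)\subset\Gamma_0(\fn)$. Since $\Gamma(N)$ moves the chosen line in $K^2$, this happens for only finitely many $\fn$.

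For (3), we have $K=F=\BQ(\cos(\pi/k))$ because $k$ is odd. By strong approximation, $\Gamma(\fn)\Gamma(N)=\Gamma$ for all $\fn$ prime to some $N'$. The group $\Gamma$ has one cusp, so $\CU(\Gamma)=0$. Thus $\CU(\Gamma')=0$ by \eqref{descent}, and \eqref{exact} gives the result. \qed

\begin{remark}
By Theorem~\ref{M2}(2) and \cite[Theorem 1]{Bu}, the group $\Gamma(\fn)$ has an irrational Rademacher symbol for all but finitely many $\fn$.
\end{remark}

\begin{remark}
The proof does not give values for $N$ and $N'$. It therefore does not decide a particular small level, such as the one treated in \cite[Theorem E]{Ti}.
\end{remark}

\section{Appendix}

Here we prove the eigenvalue bound used in \S4.2. We need the following theorem of Salehi Golsefidy \cite{SG}. Suppose that a finite symmetric subset of $\GL_n(\BZ)$ generates a group whose Zariski closure is connected and perfect, and fix $k$. Then its Cayley graphs modulo $Q^k$, for square-free $Q$, form a family of expanders. We pass to arbitrary moduli by the Solovay--Kitaev method, as in \cite{GS,Di}.

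\begin{prop}\label{gap}
For every infinite place $w$ and every $N\geq3$, the spectrum of the Laplacian on the functions of mean zero on $Y(N)_w$ is bounded below by $C^{-1}(\log N)^{-C}$.
\end{prop}
\begin{proof}
Let $M=N_0\prod_{\ell\mid N}\ell$. Let $l(k)$ be the diameter of $G/G(M^k)$ for a fixed finite symmetric generating set of $\Gamma_w$. By the theorem just quoted, $l(18)\ll\log M$.

Let $k\geq18$ and $j=\lfloor(k-1)/2\rfloor$, so that $3j\geq4k/3$. The commutator of two elements $1+M^jZ$ and $1+M^jZ'$ of $G(M^j)$ is congruent to $1+M^{2j}[Z,Z']$ modulo $M^{3j}$. This class depends only on the two elements modulo $M^k$. Every element of $2\,\mathfrak{sl}_2(\widehat\CO)$ is a sum of three brackets, and $M$ is even. So each element of $G(M^k)$ is a product of three such commutators modulo $M^{3j}$. Hence $l(3j)\leq13\,l(k)$, and by iteration $l(k)\ll k^C\log M$.

Since $N$ divides $M^k$ for some $k\ll\log N$, the Cayley graph of $G/G(N)$ has diameter $\ll(\log N)^C$. Its spectral gap is $\gg$ the inverse square of its diameter. By the comparison theorem of Brooks and Burger, in the form for finite area given in \cite[Appendix B]{EHK}, the spectral gap of $Y(N)_w$ is $\gg$ that of the graph.
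\end{proof}

\end{document}
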